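\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dd}{dd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb{Z}}

\title{Period-index in top cohomology over function fields of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that period and index agree in the third Galois cohomology of the function field of a threefold over an algebraically closed field, for all periods $2^a3^b$ prime to the characteristic. The main step is a common slot lemma for three symbols. Over an arbitrary field of diophantine dimension three, the index of such a class divides the fourth power of its period. For every prime, we bound the index over a rational function field in three variables by a polynomial in the degree of the ramification locus.
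\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a field and let $m$ be a positive integer prime to its characteristic. A field extension $L$ of $F$ \emph{splits} a class $\xi\in H^i(F,\mu_m^{\otimes j})$ if the restriction $\xi_L$ vanishes. The \emph{period} $\per(\xi)$ is the order of $\xi$. The \emph{index} $\ind(\xi)$ is the greatest common divisor of the degrees of the finite separable extensions that split $\xi$. The period divides the index, by restriction and corestriction. The period-index problem asks for a bound in the opposite direction.

We are concerned with \emph{top cohomology}, where $i$ is the cohomological dimension of $F$. Parimala and Suresh studied the case $i=3$ for curves over $p$-adic fields and for surfaces over finite fields \cite{PS10,PS16}, and Suresh treated curves over number fields \cite{Sur20}. Dijols, Parimala, Ramdorai and Ure proved a common slot lemma for curves over complete discretely valued fields. They deduced that the index of a top class divides $m$ when $m$ is prime to the residue characteristic \cite[\S 4]{DPRU}. Bounds in other degrees over such fields, and over their henselian analogues, are given in \cite{HHK23,Wan23}.

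Two conjectures describe what is expected in general. Krashen conjectured that if the diophantine dimension $\dd(F)$ is at most $d$, then the index of every class in $H^d(F,\mu_\ell^{\otimes d})$ divides $\ell$ \cite[Conjecture 1]{Kra16}. According to \cite[Conjecture 5.1]{DPRU}, if indices are bounded in the top cohomology of a field $K$ modulo a prime $\ell$, then they are bounded in the top cohomology of the function field of any curve over $K$.

The basic test case for both conjectures is the function field of a $d$-dimensional variety over an algebraically closed field. Here the local-global method of \cite{DPRU} is unavailable. An unramified top class vanishes over the completion at every divisorial valuation, but it need not be zero \cite{BE96}. For $\ell=2$, Krashen's conjecture holds for every $d$ by the theory of Pfister forms \cite[\S 1]{KM15}. For $d=2$, equality of period and index goes back to Artin and Tate when the period is $2^a3^b$ \cite{Art82}, and de Jong proved it for surfaces and all periods prime to the characteristic \cite{dJ04}. Matzri bounded the index in the Brauer group of every field of finite diophantine dimension \cite{Mat16}. To our knowledge, for $d\geq3$ and odd $\ell$ it was not known whether indices in $H^d(\mathbb{C}(x_1,\dots,x_d),\mu_\ell)$ are bounded at all.

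We settle the first of these cases. In Theorem~\ref{thm:main}, we prove that
\[
\ind(\xi)=\per(\xi)\qquad\text{for all }\xi\in H^3(F,\mu_m^{\otimes 2}),\quad m=2^a3^b,
\]
when $F$ is the function field of a threefold over an algebraically closed field. More generally, this holds for every field satisfying Tsen's condition $T_3$. It is the three-dimensional analogue of the theorem of Artin and Tate, and the new part is the prime $3$. Under the weaker hypothesis $\dd(F)\leq3$, we show in Theorem~\ref{thm:C3} that $\ind(\xi)$ divides $\per(\xi)^4$. This proves \cite[Conjecture 5.1]{DPRU} at $\ell=3$ for every field $K$ with $\cd_3(K)=\dd(K)=2$.

We do not prove either conjecture in general. For $\ell\geq5$, we obtain a bound that depends on the ramification. By Theorem~\ref{thm:poly}, a class in $H^3(\mathbb{C}(x,y,t),\mu_\ell)$ that is unramified on $\mathbb{A}^3$ outside a surface of degree $h$ has index at most $\ell\, h^{\ell\log\ell}$. The usual interpolation argument gives $\ell^h$.

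The proof of the main theorem combines two facts about symbols modulo $3$, which we may use after extensions of degree prime to $3$. First, any three symbols have a common slot. We prove this by matching characteristic polynomials in three Albert algebras, as Artin and Tate did in two algebras of degree three. Second, any sum of symbols with a common slot is a sum of two symbols. We prove this with a relative version of Matzri's Kummer spaces, in which field norms are replaced by reduced norms. Together, these facts shorten every sum of three symbols. Norm forms of Albert algebras were used earlier by Krashen and Matzri to bound the cohomological $3$-dimension \cite{KM15}.

The paper is organized as follows. Section~\ref{sec:prelim} collects background on diophantine dimension, symbols and Albert algebras, and reduces the problem to prime coefficients. In Section~\ref{sec:slot}, we study sums of symbols with a fixed slot. Section~\ref{sec:main} contains the common slot lemma and the period-index theorems. We close with open questions in Section~\ref{sec:open}.

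\section{Preliminaries}\label{sec:prelim}

\subsection{Diophantine dimension and Tsen's condition}

\begin{defn}
Let $d\geq0$ be an integer. A field $F$ is $C_d$ if every form of degree $e$ over $F$ in more than $e^d$ variables has a nontrivial zero. The least such $d$ is the \emph{diophantine dimension} $\dd(F)$. The field $F$ is $T_d$ if every system of forms of positive degrees $e_1,\dots,e_r$ in more than $e_1^d+\dots+e_r^d$ variables has a nontrivial common zero.
\end{defn}

Every $T_d$ field is $C_d$. We use the following results of Tsen, Lang and Nagata.

\begin{lemma}[{\cite{Lan52,Nag57}, \cite[Chapter 5]{Pfi95}}]\label{lem:tsen}\leavevmode
\begin{enumerate}
\item Over a $C_d$ field, any $r$ forms of the same degree $e$ in more than $re^d$ variables have a nontrivial common zero.
\item If $F$ is $C_d$ (respectively $T_d$), then every extension of $F$ of transcendence degree $n\geq0$ is $C_{d+n}$ (respectively $T_{d+n}$).
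\item Algebraically closed fields are $T_0$, and finite fields are $T_1$.
\end{enumerate}
\end{lemma}

In particular, the function field of a threefold over an algebraically closed field is $T_3$, as are all its algebraic extensions.

\subsection{Reduction to $\ell$-special fields}

Let $\ell$ be a prime. We call a field \emph{$\ell$-special} if it is perfect and its absolute Galois group is a pro-$\ell$ group. Such a field is infinite, and its finite extensions are again $\ell$-special. Every polynomial of degree less than $\ell$ splits over it. If its characteristic is not $\ell$, then it contains $\mu_\ell$, and its extensions of degree $\ell$ are Kummer extensions.

For a field $F$ with algebraic closure $F^{\mathrm{alg}}$, we write $F_\ell$ for the fixed field of a Sylow pro-$\ell$ subgroup of $\Aut(F^{\mathrm{alg}}/F)$. This field is $\ell$-special. Its finite subextensions have separable degree prime to $\ell$ over $F$.

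\begin{lemma}\label{lem:sylow}
Let $\xi\in H^i(F,\mu_m^{\otimes j})$ with $i\geq1$. If $\xi$ is split by an extension of $F_\ell$ of degree dividing $\ell^r$, then $\ell^{r+1}$ does not divide $\ind(\xi)$.
\end{lemma}

\begin{proof}
The given extension and the vanishing of $\xi$ over it both descend to a finite subextension $E$ of $F_\ell/F$. Thus $\xi$ is split by an extension $L$ of $E$ of degree dividing $\ell^r$. Purely inseparable extensions do not change Galois cohomology, so the separable closure of $F$ in $L$ also splits $\xi$. Its degree over $F$ is not divisible by $\ell^{r+1}$.
\end{proof}

The next lemma passes from prime to composite coefficients. Its first part is the usual d\'evissage, which is also used in \cite[\S 3]{DPRU}.

\begin{lemma}\label{lem:devissage}
Let $m$ be prime to the characteristic of $F$ and let $r\geq1$. Suppose that for every prime $\ell\mid m$ and every finite extension $E$ of $F_\ell$, each class in $H^3(E,\Z/\ell)$ is split by an extension of $E$ of degree dividing $\ell^r$. Then:
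\begin{enumerate}
\item $\ind(\xi)\mid m^r$ for every $j$ and every $\xi\in H^3(F,\mu_m^{\otimes j})$;
\item $\ind(\xi)\mid\per(\xi)^r$ for every $\xi\in H^3(F,\mu_m^{\otimes 2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be any prime and let $M$ be the $\ell$-primary part of $\mu_m^{\otimes j}$, of order $\ell^a$. The part of $\xi$ of order prime to $\ell$ vanishes over $F_\ell$. We claim that if $E/F_\ell$ is finite, then each class in $H^3(E,M)$ is split by an extension of degree dividing $\ell^{ar}$. This is clear for $a=0$. For $a>0$, we have $M/\ell M\cong\Z/\ell$ over $E$. After an extension of degree dividing $\ell^r$, the class maps to zero in the cohomology of $M/\ell M$. It then comes from the cohomology of $\ell M$, and the claim follows by induction on $a$. Lemma~\ref{lem:sylow} now gives (1).

For (2), write $\Z/n(2)=\mu_n^{\otimes2}$ and $e=\per(\xi)$. Multiplication by $e$ factors as
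\[
\Z/m(2)\twoheadrightarrow\Z/(m/e)(2)\hookrightarrow\Z/m(2).
\]
The map $H^2(F,\Z/m(2))\to H^2(F,\Z/e(2))$ is onto by the Merkurjev--Suslin theorem \cite{MS82}. Hence the second arrow is injective on $H^3$, and $\xi$ maps to zero in $H^3(F,\Z/(m/e)(2))$. It therefore comes from $H^3(F,\Z/e(2))$, and we apply (1) with $e$ in place of $m$.
\end{proof}

\subsection{Symbols}\label{subsec:symbols}

Suppose that $F$ contains a primitive $\ell$-th root of unity, which we fix. We write $H^i(F)=H^i(F,\Z/\ell)$ and identify $H^1(F)$ with $F^\times/F^{\times\ell}$. A \emph{symbol} is a cup product $(a_1,\dots,a_i)=(a_1)\cup\dots\cup(a_i)$, possibly zero. The \emph{ideal generated by} $c_1,\dots,c_s\in F^\times$ is the ideal of the ring $H^*(F)$ generated by $(c_1),\dots,(c_s)$. Its elements are split by $F(\sqrt[\ell]{c_1},\dots,\sqrt[\ell]{c_s})$, an extension of degree dividing $\ell^s$.

We need two consequences of the norm residue theorem of Rost and Voevodsky \cite{Voe11}. For the second, see \cite[Proposition 5.2]{Voe03} and \cite[Theorem 5]{LMS07}.

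\begin{thm}\label{thm:normresidue}
Let $F$ be an $\ell$-special field of characteristic different from $\ell$, and let $i\geq1$.
\begin{enumerate}
\item Every class in $H^i(F)$ is a sum of symbols.
\item For $c\in F^\times$, the kernel of $H^i(F)\to H^i(F(\sqrt[\ell]{c}))$ is $(c)\cup H^{i-1}(F)$.
\end{enumerate}
\end{thm}

If $\ell$ is odd, then $(-1)=0$ and $(x,x)=0$. Expanding the Steinberg relation for $x/(x+y)$ and $y/(x+y)$, we obtain for $x,y\in F^\times$
\begin{equation}\label{eq:steinberg}
(x,y)=\begin{cases}(x+y,\,y/x)&\text{if }x+y\neq0,\\ 0&\text{if }x+y=0.\end{cases}
\end{equation}
If $A$ is a central division algebra with class $[A]\in H^2(F)$, then
\begin{equation}\label{eq:nrd}
[A]\cup(\Nrd_A(w))=0\qquad\text{for all }w\in A^\times.
\end{equation}
This is the projection formula, applied to a maximal subfield of $A$ containing $w$.

At the prime $2$, we rely on the following known result.

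\begin{thm}[{\cite[\S 1]{KM15}}]\label{thm:two}
If $F$ is a $C_d$ field of characteristic different from $2$ and $d\geq1$, then every class in $H^d(F,\Z/2)$ is a symbol.
\end{thm}

\subsection{The first Tits construction}

Let $A$ be a central simple algebra of degree $3$ over a field $F$, and let $c\in F^\times$. The first Tits construction makes $J=A\oplus A\oplus A$ into an Albert algebra of dimension $27$, with unit $1_J=(1,0,0)$. We only need its cubic norm form
\begin{equation}\label{eq:tits}
N(x_0,x_1,x_2)=\Nrd(x_0)+c\Nrd(x_1)+c^{-1}\Nrd(x_2)-\Trd(x_0x_1x_2).
\end{equation}

\begin{thm}[{Tits; see \cite[Theorem 6]{McC69} and \cite[\S 39]{KMRT}}]\label{thm:tits}
The form $N$ has a nontrivial zero if and only if $c\in\Nrd(A^\times)$.
\end{thm}

This holds in every characteristic, and \eqref{eq:tits} commutes with extension of scalars. Suppose that the characteristic is not $3$. By the projection formula, every extension of $F$ over which $N$ has a nontrivial zero splits the class $[A]\cup(c)\in H^3(F,\mu_3^{\otimes2})$.

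\section{Sums of symbols with a fixed slot}\label{sec:slot}

Throughout this section, $\ell$ is an odd prime and $F$ is an $\ell$-special field of characteristic different from $\ell$.

\begin{defn}
Let $c\in F^\times$ and $\xi\in(c)\cup H^2(F)$. The \emph{$c$-length} of $\xi$ is the least $k\geq0$ such that $\xi=\sum_{i=1}^k(c,a_i,b_i)$ for some $a_i,b_i\in F^\times$.
\end{defn}

To a sum of $k$ symbols in $H^2(F)$, Matzri attaches a form of degree $\ell$ in $\ell k+1$ variables whose values are slots of the sum \cite[\S 3]{Mat16}. We adapt his recursion. Multiplying the sum by $(c)$ allows us to use $\ell$ times as many variables.

\begin{lemma}\label{lem:form}
Let $\xi\in(c)\cup H^2(F)$ have $c$-length $k\geq1$. There is an anisotropic form $\varphi$ of degree $\ell$ in $\ell^2k+\ell$ variables with the following property. For every nonzero value $z$ of $\varphi$, there is $d\in F^\times$ such that $\xi-(c,z,d)$ has $c$-length at most $k-1$.
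\end{lemma}

\begin{proof}
We use induction on $k$. Write $\xi=\xi'+(c,a,b)$, where $\xi'$ has $c$-length $k-1$. Since $(c,a,b)\neq0$, the element $c$ is not an $\ell$-th power, and the symbol algebra $A$ of degree $\ell$ with class $(c,a)$ is a division algebra.

If $k=1$, let $\varphi'$ be the norm form of $F(\sqrt[\ell]{c})/F$. If $k>1$, let $\varphi'$ be the form attached to $\xi'$ by induction. In both cases $\varphi'$ is anisotropic and has $\ell^2(k-1)+\ell$ variables. For every nonzero value $u$ of $\varphi'$ and every $e\in F^\times$,
\begin{equation}\label{eq:absorb}
\xi'+(c,u,e)\quad\text{has $c$-length at most }k-1.
\end{equation}
Indeed, if $k=1$, then $\xi'=0$ and $(c,u)=0$. If $k>1$, then $\xi'=\xi''+(c,u,d')$ with $\xi''$ of $c$-length at most $k-2$, and the class in \eqref{eq:absorb} equals $\xi''+(c,u,d'e)$.

Define
\[
\varphi(v,w)=a\,\varphi'(v)+b\,\Nrd_A(w),\qquad w\in A.
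\]
This form has $\ell^2k+\ell$ variables. Let $(v,w)\neq(0,0)$ and $z=\varphi(v,w)$. Put $b'=b\Nrd_A(w)$ if $w\neq0$, and $b'=b$ if $w=0$. By \eqref{eq:nrd}, we have $(c,a,b)=(c,a,b')$.

If $v=0$, then $z=b'\neq0$ and $\xi=\xi'+(c,z,a^{-1})$, as required. If $v\neq0$, put $u=\varphi'(v)\neq0$. Then
\[
\xi=\bigl(\xi'+(c,u,1/b')\bigr)+(c,au,b'),
\]
and the first summand has $c$-length at most $k-1$ by \eqref{eq:absorb}. As $\xi$ has $c$-length $k$, it follows that $(au,b')\neq0$. If $w=0$, then $z=au$ and we are done. If $w\neq0$, then $z=au+b'$. In this case \eqref{eq:steinberg} shows that $z\neq0$ and that $(c,au,b')=(c,z,b'/(au))$.
\end{proof}

\begin{cor}\label{cor:length}
If $F$ is $C_3$, then every class in $(c)\cup H^2(F)$ has $c$-length at most $\ell-1$.
\end{cor}

\begin{proof}
The form in Lemma~\ref{lem:form} is anisotropic, so $\ell^2k+\ell\leq\ell^3$.
\end{proof}

The same forms let us split several symbols at once, even when they have no slot in common.

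\begin{lemma}\label{lem:interpolation}
Suppose that $F$ is $C_3$. Let $n>r\geq1$ be integers with $n-r\leq\ell$ and $n(\ell^2+\ell)>r\ell^3$. Then any $n$ symbols in $H^3(F)$ lie in an ideal generated by $n-r$ elements of $F^\times$.
\end{lemma}

\begin{proof}
Discarding zero symbols and repeating others, we may assume that the symbols $\gamma_i=(c_i,a_i,b_i)$, $1\leq i\leq n$, are nonzero. After multiplying the $c_i$ by $\ell$-th powers, we may also assume that they are distinct. Lemma~\ref{lem:form}, with $c=c_i$ and $k=1$, attaches to $\gamma_i$ an anisotropic form $\varphi_i$ in $\ell^2+\ell$ variables.

As $g$ runs over the polynomials in $F[t]$ of degree less than $n-r$, the vectors $(g(c_1),\dots,g(c_n))$ form a subspace of codimension $r$ in $F^n$. Requiring $(\varphi_1(v_1),\dots,\varphi_n(v_n))$ to lie in this subspace imposes $r$ homogeneous equations of degree $\ell$ on $n(\ell^2+\ell)$ variables. By Lemma~\ref{lem:tsen}(1), there is a nontrivial solution. We obtain a polynomial $g$ of degree less than $n-r$ with
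\[
g(c_i)=\varphi_i(v_i)\qquad(1\leq i\leq n).
\]
Since the $\varphi_i$ are anisotropic, $g\neq0$. Since $\deg g<\ell$, we may write $g=\lambda\prod_j(t-\rho_j)$ with $\lambda\in F^\times$ and $\rho_j\in F$. Let $I$ be the ideal generated by $\lambda$ and the nonzero $\rho_j$. There are at most $n-r$ generators.

If $v_i=0$, then $c_i$ is one of the $\rho_j$, so $\gamma_i\in I$. If $v_i\neq0$, then $g(c_i)\neq0$ and $\gamma_i=(c_i,g(c_i),d_i)$ for some $d_i\in F^\times$. Now
\[
(c_i,g(c_i))=(c_i,\lambda)+\sum_j(c_i,\rho_j-c_i).
\]
By \eqref{eq:steinberg}, the $j$-th term of the sum vanishes if $\rho_j=0$, and is a multiple of $(\rho_j)$ otherwise. Hence $\gamma_i\in I$.
\end{proof}

\section{The main theorems}\label{sec:main}

We first prove the common slot lemma and deduce that period equals index over $T_3$ fields. We then treat $C_3$ fields, where only systems of equations of equal degrees are at our disposal. Finally, we turn to arbitrary primes.

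\begin{thm}[Common slot lemma]\label{thm:commonslot}
Let $F$ be a $T_3$ field of characteristic different from $3$. For $i=1,2,3$, let $A_i$ be a central simple $F$-algebra of degree $3$ and let $c_i\in F^\times$. Then the three classes $[A_i]\cup(c_i)\in H^3(F,\mu_3^{\otimes2})$ are split by a common extension of $F$ of degree dividing $3$.
\end{thm}

\begin{proof}
There is nothing to prove if all three classes vanish. Otherwise, we replace any zero class by a copy of a nonzero one. Let $J_i$ be the first Tits construction for $(A_i,c_i)$, with unit $1_i$ and norm $N_i$. By Theorem~\ref{thm:tits}, each $N_i$ is anisotropic. For $x\in J_i$, write
\[
N_i(t\,1_i-x)=t^3-\tau_i(x)\,t^2+\sigma_i(x)\,t-N_i(x),
\]
where $\tau_i$ is a linear form and $\sigma_i$ is a quadratic form. Since $\tau_i(1_i)=3\neq0$, the space $J_i^0=\ker\tau_i$ has dimension $26$ and does not contain $1_i$.

On $J_1^0\oplus J_2^0\oplus J_3^0$, consider the system
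\[
\sigma_1(x_1)=\sigma_2(x_2)=\sigma_3(x_3),\qquad N_1(x_1)=N_2(x_2)=N_3(x_3).
\]
It consists of two quadratic and two cubic equations in $78$ variables, and
\[
2\cdot2^3+2\cdot3^3=70<78.
\]
As $F$ is $T_3$, there is a solution $(x_1,x_2,x_3)$ with $x_j\neq0$ for some $j$. The monic cubic polynomial $P(t)=N_i(t\,1_i-x_i)$ does not depend on $i$.

For every $\lambda\in F$, the vector $\lambda1_j-x_j$ is nonzero, so $P(\lambda)\neq0$. Thus $P$ is irreducible. Let $L=F(\theta)$, where $\theta$ is a root of $P$. Since $\theta\notin F$, the vector $\theta1_i-x_i\in J_i\otimes_FL$ is nonzero for every $i$. Its norm is $P(\theta)=0$. By Theorem~\ref{thm:tits}, the cubic extension $L$ splits all three classes.
\end{proof}

Splitting three symbols at once is exactly what Corollary~\ref{cor:length} requires at $\ell=3$.

\begin{prop}\label{prop:special}
Let $F$ be a $3$-special $T_3$ field of characteristic different from $3$. Every class $\xi\in H^3(F,\Z/3)$ can be written as
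\[
\xi=(c,a_1,b_1)+(c,a_2,b_2)
\]
with $c,a_1,b_1,a_2,b_2\in F^\times$. In particular, $\xi$ is split by $F(\sqrt[3]{c})$.
\end{prop}

\begin{proof}
Let $\mathcal{D}$ be the set of classes of the displayed form. It contains $0$. By Theorem~\ref{thm:normresidue}(1), it suffices to show that $\eta+\gamma\in\mathcal{D}$ whenever $\eta\in\mathcal{D}$ and $\gamma$ is a symbol.

The class $\eta+\gamma$ is a sum of three symbols. By Theorem~\ref{thm:commonslot}, it is split by an extension of degree dividing $3$. As $F$ is $3$-special, this extension is $F(\sqrt[3]{c})$ for some $c\in F^\times$. Theorem~\ref{thm:normresidue}(2) gives $\eta+\gamma\in(c)\cup H^2(F)$. By Corollary~\ref{cor:length}, its $c$-length is at most $2$. Hence $\eta+\gamma\in\mathcal{D}$.
\end{proof}

\begin{thm}\label{thm:main}
Let $F$ be a $T_3$ field, for example the function field of a threefold over an algebraically closed field. Let $m=2^a3^b$ be prime to the characteristic of $F$. Then
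\[
\ind(\xi)=\per(\xi)\qquad\text{for every }\xi\in H^3(F,\mu_m^{\otimes2}).
\]
For every $j$, the index of every class in $H^3(F,\mu_m^{\otimes j})$ divides $m$.
\end{thm}

\begin{proof}
Let $\ell\mid m$ be prime and let $E$ be a finite extension of $F_\ell$. Then $E$ is $\ell$-special and $T_3$. Every class in $H^3(E,\Z/\ell)$ is split by an extension of degree dividing $\ell$. This follows from Theorem~\ref{thm:two} if $\ell=2$, and from Proposition~\ref{prop:special} if $\ell=3$. We conclude by Lemma~\ref{lem:devissage} with $r=1$, since the period divides the index.
\end{proof}

When $F$ contains an algebraically closed field, all twists are isomorphic, so the equality holds in $H^3(F,\mu_m)$ as well. No assumption is made on the ramification of $\xi$ or on the geometry of the threefold.

\medskip

The proof of Theorem~\ref{thm:commonslot} uses equations of two different degrees. Over a $C_3$ field, we replace it by Lemma~\ref{lem:interpolation} and the following lemma. Both use only cubic equations when $\ell=3$.

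\begin{lemma}\label{lem:five}
Let $F$ be a $3$-special $C_3$ field of characteristic different from $3$. For $1\leq i\leq5$, let $c_i\in F^\times$ and $\xi_i\in(c_i)\cup H^2(F)$. There is $z\in F^\times$ such that each $\xi_i$ is congruent to a symbol modulo $(z)\cup H^2(F)$.
\end{lemma}

\begin{proof}
We may discard the $\xi_i$ that are symbols. Let $\xi_1,\dots,\xi_s$ be the remaining classes, and assume that $s\geq1$. By Corollary~\ref{cor:length}, each $\xi_i$ has $c_i$-length $2$. Let $\varphi_i$ be the cubic form in $21$ variables given by Lemma~\ref{lem:form}, and put
\[
\psi_i(y,v)=c_iy^3+\varphi_i(v).
\]
We claim that if $(y,v)\neq(0,0)$, then $z=\psi_i(y,v)$ is nonzero and $\xi_i$ is congruent to a symbol modulo $(z)\cup H^2(F)$.

If $v=0$, then $(z)=(c_i)$ and the claim is clear. If $v\neq0$, put $u=\varphi_i(v)\neq0$. Then $\xi_i=\gamma+(c_i,u,d)$ for a symbol $\gamma$ and some $d\in F^\times$. If $y=0$, then $z=u$ and the claim follows. If $y\neq0$, then $(c_iy^3,u)=(c_i,u)$, and this class is nonzero because $\xi_i$ is not a symbol. By \eqref{eq:steinberg}, we have $z\neq0$, and $(c_i,u)$ is a multiple of $(z)$. This proves the claim.

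The system $\psi_1=\dots=\psi_s$, in separate sets of variables, consists of $s-1$ cubic equations in $22s$ variables. Since $s\leq5$, we have $22s>27(s-1)$. By Lemma~\ref{lem:tsen}(1), there is a nontrivial solution. One of its $s$ components is nonzero, so the common value $z$ is nonzero. Hence all components are nonzero, and the claim applies to every $\xi_i$.
\end{proof}

\begin{thm}\label{thm:C3}
Let $F$ be a field with $\dd(F)\leq3$, and let $m=2^a3^b$ be prime to the characteristic of $F$. Then $\ind(\xi)\mid\per(\xi)^4$ for every $\xi\in H^3(F,\mu_m^{\otimes2})$. For every $j$, the index of every class in $H^3(F,\mu_m^{\otimes j})$ divides $m^4$.
\end{thm}

\begin{proof}
Let $E$ be a $3$-special $C_3$ field of characteristic different from $3$. By Lemma~\ref{lem:devissage} and Theorem~\ref{thm:two}, it suffices to show that every $\xi\in H^3(E,\Z/3)$ lies in an ideal generated by four elements of $E^\times$.

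By Theorem~\ref{thm:normresidue}(1), we can write $\xi=\xi_1+\dots+\xi_q$ with $\xi_i\in(c_i)\cup H^2(E)$. Choose $q$ minimal and suppose that $q\geq5$. Lemma~\ref{lem:five} gives $z\in E^\times$ and symbols $\gamma_1,\dots,\gamma_5$ with $\xi_i-\gamma_i\in(z)\cup H^2(E)$. Lemma~\ref{lem:interpolation} applies with $n=5$ and $r=2$, since $5\cdot12>2\cdot27$. It places the $\gamma_i$ in an ideal generated by three elements. These elements, together with $z$ and $c_6,\dots,c_q$, generate an ideal containing $\xi$. There are $q-1$ of them, which contradicts the choice of $q$.
\end{proof}

\begin{cor}\label{cor:conjecture}
Let $K$ be a $C_2$ field of characteristic different from $3$, and let $F$ be the function field of a curve over $K$. The index of every class in $H^3(F,\mu_3)$ divides $81$. If $K$ is $T_2$, it divides $3$.
\end{cor}

\begin{proof}
Combine Lemma~\ref{lem:tsen}(2) with Theorems~\ref{thm:C3} and~\ref{thm:main}.
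\end{proof}

We now allow arbitrary primes. For a class $\xi$ over a rational function field $K(t)$, let $h(\xi)$ be the sum of the degrees of the closed points of $\mathbb{A}^1_K$ at which $\xi$ has nonzero residue. The next proof follows the Euclidean algorithm for symbols (compare \cite{Mil70,RT83}). The diophantine condition lets us lower the degree by a fixed proportion at each step. With Proposition~\ref{prop:special} as input, the argument also applies in dimension four.

\begin{thm}\label{thm:poly}
Let $K$ be the function field of an $n$-dimensional variety over an algebraically closed field, and let $\ell$ be a prime different from the characteristic. Assume that we are in one of the following cases:
\begin{enumerate}
\item $n=2$ and $D=\ell$;
\item $n=3$, $\ell=3$ and $D=9$.
\end{enumerate}
Let $h\geq1$ and let $\xi\in H^{n+1}(K(t),\mu_\ell)$ satisfy $h(\xi)\leq h$. Then $\ind(\xi)$ divides $\ell^{1+\lfloor D\log h\rfloor}$. In particular, $\ind(\xi)\leq\ell\,h^{D\log\ell}$, where $\log$ is the natural logarithm.
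\end{thm}

\begin{proof}
Put $s=1+\lfloor D\log h\rfloor$. We may choose $K(t)_\ell$ to contain $K_\ell(t)$, and passing from $K$ to $K_\ell$ does not increase $h(\xi)$. Moreover, $\xi$ vanishes over $K(t)_p$ for every prime $p\neq\ell$. By Lemma~\ref{lem:sylow}, it is therefore enough to replace $K$ by $K_\ell$ and to show that $\xi$ lies in an ideal generated by $s$ elements of $K(t)^\times$.

Now $K$ is $\ell$-special and $T_n$, and $H^{n+1}(K)=0$. For every $i\geq1$, the residues at the closed points $x\in\mathbb{A}^1_K$ give an exact sequence \cite[\S 6.9]{GS17}
\begin{equation}\label{eq:faddeev}
0\longrightarrow H^i(K)\longrightarrow H^i(K(t))\xrightarrow{\ (\partial_x)\ }\bigoplus_xH^{i-1}(K(x))\longrightarrow0.
\end{equation}
We choose signs so that $\partial_x(\Gamma\cup(g))=\partial_x(\Gamma)\cup(g(x))$ when $g$ is a unit at $x$. Let $S$ be the set of points with $\partial_x(\xi)\neq0$. If $S$ is empty, then $\xi=0$. Assume that it is not.

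\emph{Step 1: the residues.} For $x\in S$, we claim that $\partial_x(\xi)=\eta_x\cup(b_x)$, where $\eta_x\in H^{n-1}(K(x))$ has the following property. There is an anisotropic form $N_x$ over $K(x)$, of degree $D$ in $D^{n-1}$ variables, such that $\eta_x\cup(N_x(v))=0$ for all $v\neq0$.

In case (1), the residue is a Brauer class defined over the function field of a surface. It has index $\ell$ by de Jong's theorem \cite{dJ04}. As $K(x)$ is $\ell$-special, it is a symbol $(a_x,b_x)$. We take $\eta_x=(a_x)$ and let $N_x$ be the norm form of $K(x)(\sqrt[\ell]{a_x})$.

In case (2), Proposition~\ref{prop:special} gives $\partial_x(\xi)=\eta_x\cup(b_x)$, where $\eta_x\neq0$ is a sum of two symbols in $H^2(K(x))$. So $\eta_x$ is the class of a division algebra $A$ of degree $3$ or $9$. If the degree is $9$, take $N_x=\Nrd_A$. If the degree is $3$, choose a basis $e_1,\dots,e_9$ of $A$ and take
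\[
N_x(w_1,\dots,w_9)=\Nrd_A\Bigl(\sum_{i=1}^9\Nrd_A(w_i)\,e_i\Bigr),\qquad w_i\in A.
\]
In either case the claim follows from \eqref{eq:nrd}.

\emph{Step 2: lowering the ramification.} Put $\delta=h(\xi)$ and $r=\lceil\delta/D\rceil-1$. Evaluation identifies the polynomials in $K[t]$ of degree less than $\delta$ with $\prod_{x\in S}K(x)$. Those of degree less than $\delta-r$ form a subspace of codimension $r$. Requiring $(b_xN_x(v_x))_{x\in S}$ to lie in this subspace imposes $r$ homogeneous equations of degree $D$ over $K$ on $\delta D^{n-1}>rD^n$ variables. There is a nontrivial solution. It gives a nonzero polynomial $g\in K[t]$ with
\[
\deg g\leq\delta-\lceil\delta/D\rceil,\qquad g(x)=b_xN_x(v_x)\quad(x\in S).
\]

Let $S'=\{x\in S: g(x)\neq0\}$. By \eqref{eq:faddeev}, there is $\Gamma\in H^n(K(t))$ with residue $\eta_x$ at each $x\in S'$ and residue zero at all other points of $\mathbb{A}^1_K$. For $x\in S'$, we have
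\[
\partial_x(\Gamma\cup(g))=\eta_x\cup(b_xN_x(v_x))=\partial_x(\xi).
\]
Hence $\xi-\Gamma\cup(g)$ has nonzero residues only at zeros of $g$, and
\[
h\bigl(\xi-\Gamma\cup(g)\bigr)\leq(1-1/D)\,h(\xi).
\]

We repeat these two steps. Since $(1-1/D)^sh\leq e^{-s/D}h<1$, after at most $s$ rounds the remaining class has no nonzero residues. It vanishes by \eqref{eq:faddeev}. Thus $\xi$ lies in the ideal generated by the polynomials $g$ that were used, and there are at most $s$ of them.
\end{proof}

\section{Open questions}\label{sec:open}

\subsection{Larger primes}

For $\ell\geq5$, we do not know whether indices in the group $H^3(\mathbb{C}(x,y,t),\mu_\ell)$ are bounded independently of the ramification. The results of Section~\ref{sec:slot} hold for every odd prime, and they single out the following question.

\begin{ques}\label{ques:symbol}
Let $F$ be an $\ell$-special field of transcendence degree three over an algebraically closed field of characteristic different from $\ell$. Is every class in $(c)\cup H^2(F)$ a symbol, for every $c\in F^\times$?
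\end{ques}

For odd $\ell$, a positive answer would bound all indices in $H^3(F)$ by $\ell^{\ell-1}$. Indeed, Lemma~\ref{lem:interpolation} with $n=\ell$ and $r=1$ places any $\ell$ symbols in an ideal with $\ell-1$ generators. Their sum would then be a sum of $\ell-1$ symbols. For $\ell=3$, the question asks whether the two symbols in Proposition~\ref{prop:special} can be replaced by one.

\subsection{Higher dimensions and general fields}

We do not know whether the exponent $4$ in Theorem~\ref{thm:C3} can be lowered to $1$ without Tsen's condition, as Krashen's conjecture predicts. In degrees $d\geq4$, we know no analogue of the cubic form \eqref{eq:tits} in $3^d$ variables. The next case to consider is whether indices in $H^4(\mathbb{C}(x_1,\dots,x_4),\mu_3)$ are bounded. Theorem~\ref{thm:main} shows that the hypothesis of \cite[Conjecture 5.1]{DPRU} holds for $K=\mathbb{C}(x_1,x_2,x_3)$ and $\ell=3$, so that conjecture predicts such a bound.

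\begin{thebibliography}{KMRT98}

\bibitem[Art82]{Art82} M. Artin, \emph{Brauer--Severi varieties}, in: Brauer groups in ring theory and algebraic geometry (Wilrijk, 1981), Lecture Notes in Math. 917, Springer, 1982, 194--210.

\bibitem[BE96]{BE96} S. Bloch and H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996), 303--314.

\bibitem[dJ04]{dJ04} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004), 71--94.

\bibitem[DPRU23]{DPRU} S. Dijols, R. Parimala, S. Ramdorai and C. Ure, \emph{Period-index in top cohomology over semiglobal fields}, arXiv:2312.03934.

\bibitem[GS17]{GS17} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, 2nd ed., Cambridge University Press, 2017.

\bibitem[HHK23]{HHK23} D. Harbater, J. Hartmann and D. Krashen, \emph{Bounding cohomology classes over semiglobal fields}, arXiv:2203.06770.

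\bibitem[KMRT98]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc. Colloq. Publ. 44, 1998.

\bibitem[Kra16]{Kra16} D. Krashen, \emph{Period and index, symbol lengths, and generic splittings in Galois cohomology}, Bull. Lond. Math. Soc. 48 (2016), 985--1000.

\bibitem[KM15]{KM15} D. Krashen and E. Matzri, \emph{Diophantine and cohomological dimensions}, Proc. Amer. Math. Soc. 143 (2015), 2779--2788.

\bibitem[Lan52]{Lan52} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952), 373--390.

\bibitem[LMS07]{LMS07} N. Lemire, J. Min\'a\v{c} and J. Swallow, \emph{Galois module structure of Galois cohomology and partial Euler--Poincar\'e characteristics}, J. Reine Angew. Math. 613 (2007), 147--173.

\bibitem[Mat16]{Mat16} E. Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. 368 (2016), 413--427.

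\bibitem[McC69]{McC69} K. McCrimmon, \emph{The Freudenthal--Springer--Tits constructions of exceptional Jordan algebras}, Trans. Amer. Math. Soc. 139 (1969), 495--510.

\bibitem[MS82]{MS82} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.

\bibitem[Mil70]{Mil70} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970), 318--344.

\bibitem[Nag57]{Nag57} M. Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 30 (1957), 237--241.

\bibitem[PS10]{PS10} R. Parimala and V. Suresh, \emph{The $u$-invariant of the function fields of $p$-adic curves}, Ann. of Math. 172 (2010), 1391--1405.

\bibitem[PS16]{PS16} R. Parimala and V. Suresh, \emph{Degree three cohomology of function fields of surfaces}, arXiv:1012.5367.

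\bibitem[Pfi95]{Pfi95} A. Pfister, \emph{Quadratic forms with applications to algebraic geometry and topology}, London Math. Soc. Lecture Note Ser. 217, Cambridge University Press, 1995.

\bibitem[RT83]{RT83} S. Rosset and J. Tate, \emph{A reciprocity law for $K_2$-traces}, Comment. Math. Helv. 58 (1983), 38--47.

\bibitem[Sur20]{Sur20} V. Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, Algebra Number Theory 14 (2020), 701--729.

\bibitem[Voe03]{Voe03} V. Voevodsky, \emph{Motivic cohomology with $\mathbb{Z}/2$-coefficients}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003), 59--104.

\bibitem[Voe11]{Voe11} V. Voevodsky, \emph{On motivic cohomology with $\mathbb{Z}/l$-coefficients}, Ann. of Math. 174 (2011), 401--438.

\bibitem[Wan23]{Wan23} Y. Wang, \emph{Patching for \'etale algebras and the period-index problem for higher degree Galois cohomology groups over Hensel semi-global fields}, arXiv:2310.20119.

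\end{thebibliography}

\end{document}
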